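\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\xdag{x^\dagger}
\def\zdag{z^\dagger}
\def\ydel{y^\delta}
\def\cB{\mathcal{B}}
\def\cJ{\mathcal{J}}
\def\cX{\mathcal{X}}

\begin{document}

\title{Stable recovery of exponential sums without frequency separation by an Ivanov type Gauss-Newton method under a tangential cone condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the reconstruction of a sum of $s$ complex exponentials, with unknown and arbitrarily close frequencies, on a window of $n$ points from few noisy samples. We show that $O(s\log^2(2s)\log^2 n)$ samples suffice to recover every such sum in polynomial time, with an error bounded by an absolute multiple of the noise level. At least $2s$ samples are necessary, while the earlier bounds known to us grow at least quadratically in $s$, even with unlimited computing time. The method is the Ivanov version of the iteratively regularized Gauss-Newton method (IRGNM), applied to the signal and to filters that reproduce it. In a suitable non-Hilbert data norm, a tangential cone condition holds on the whole admissible set, so no initial guess is needed. We also treat uniformly distributed samples and signals in continuous time.
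\end{abstract}

\section{Introduction}

The inverse problem treated here is to reconstruct an exponential sum
\begin{equation}\label{expsum}
\xdag(t)=\sum_{j=1}^s c_j\lambda_j^t\,,\qquad c_j\in\C\,,\quad \lambda_j\in\C\setminus\{0\}\,,
\end{equation}
on $[n]=\{1,\ldots,n\}$ from $m\ll n$ of its values. Only the bound $s\leq n$ on the number of terms is known. For $\lambda_j=e^{i\omega_j}$, this is a signal whose frequencies need not lie on a grid. We work with the larger class $\cX_s$ of all sequences that belong to some shift invariant subspace of $\C^\Z$ of dimension at most $s$. It also contains the confluent limits of \eqref{expsum}, such as polynomials of degree less than $s$.

We write $S$ for the sampling operator. The data $\ydel$ are arbitrary subject to
\begin{equation}\label{delta}
\|S\xdag-\ydel\|\leq\delta\,,
\end{equation}
where the norm is Euclidean, each sample being weighted by the number of grid points that it represents. For $\delta=0$, Prony's method recovers $\xdag$ from $2s$ consecutive values. For $\delta>0$, the determination of clustered $\lambda_j$ is exponentially ill-conditioned \cite{Moitra}. The signal itself may still be recoverable, and the question is how many samples are needed to achieve $\|\hat x-\xdag\|_2\leq C\delta$ with an absolute constant $C$.

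\medskip

Sample sizes nearly linear in $s$ are available under additional hypotheses. Tang, Bhaskar, Shah and Recht \cite{TBSR} assume exact data, random phases, and frequencies separated by a multiple of $1/n$. The bound of Chen and Chi \cite{ChenChi} contains an incoherence parameter that blows up when frequencies merge, and their noise amplification grows with $n$. The results of \cite{AKMMVZ} require prior knowledge of where the spectrum lies.

Without such hypotheses, the first efficient algorithm is due to Chen, Kane, Price and Song \cite{CKPS}. It works in continuous time and uses a high power of $s$ many samples. Chen and Price \cite{ChenPrice} reduced this to $s^4$, up to logarithms, using exhaustive search. Song, Sun, Weinstein and Zhang \cite{SSWZ} attained $s^4$ efficiently. Searching over a net of frequencies can give quadratic bounds, see \cite{KLMMS} for a related Toeplitz problem. Li, Liu and Moitra \cite{LLM} made the number of terms in the output nearly linear in $s$, but not the number of samples. To our knowledge it has remained open whether nearly linearly many samples suffice, even if computing time is disregarded.

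We answer this question affirmatively. Theorem \ref{th:main} provides one set of
\[
m=O\bigl(s\log^2(2s)\log^2n\bigr)
\]
points such that, for all $\xdag\in\cX_s$, all data satisfying \eqref{delta} and all $\varepsilon\in(0,1]$, a reconstruction with
\begin{equation}\label{goal}
\|\hat x-\xdag\|_2\leq19\,\delta+\varepsilon\|\xdag\|_2
\end{equation}
can be computed in time polynomial in $n$ and $\log(1/\varepsilon)$. The sample set does not depend on $\varepsilon$, and $\delta$ need not be known.

\medskip

The frequencies do not appear in our method. We take as unknown a pair $z=(x,\varphi)$ consisting of a signal and a filter, and impose the model and observation equations
\begin{equation}\label{modobs}
x-\varphi*x=0\,,\qquad Sx=y\,.
\end{equation}
After localization to subintervals, this system takes the form $F(z)=y$. Starting from $z_0=0$, we apply the Ivanov type IRGNM of Kaltenbacher and Previatti de Souza \cite{KP},
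\begin{equation}\label{IRGNM}
z_{k+1}\in\operatorname*{argmin}_{z\in\cB}\ Q_k(z)\,,\qquad Q_k(z)=\|F(z_k)+F'(z_k)(z-z_k)-\ydel\|\,,
\end{equation}
where the set $\cB$ imposes a bound on the filters.

The key idea of \cite{KP} is to compare the minimizer in \eqref{IRGNM} with the exact solution. Under the tangential cone condition \cite{Scherzer}, this yields a contractive recursion for the residual. The argument works in any data norm and needs no stability of the parameter, which suits \eqref{modobs}, where the filter is not even unique. We use the cone condition in the form
\begin{equation}\label{tangcone}
\|F(\tilde z)-F(z)-F'(z)(\tilde z-z)\|\leq\tfrac15\bigl(\|F(\tilde z)-y\|+\|F(z)-y\|\bigr)\quad\mbox{for all }z,\tilde z\in\cB\,.
\end{equation}
Our main observation is that \eqref{tangcone} holds on all of $\cB$ if the model equation is measured in the $\ell^1$ norm of its Fourier coefficients.

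Two further ingredients are borrowed. Reproducing filters of small norm come from the work of Juditsky and Nemirovski \cite{JN}, Ostrovsky, Harchaoui, Juditsky and Nemirovski \cite{OHJN}, and Ostrovskii \cite{Ostrovskii} on denoising when all samples are observed. The last paper also uses windows that shrink towards the boundary. The second ingredient is the restricted isometry property of subsampled Fourier matrices \cite{RV,HR}. We also note that our sampling density resembles the one in \cite{ChenPrice}, and that iterative fitting of a filter to a signal goes back at least to \cite{SM}.

The paper has the following structure. Section \ref{sec:conv} derives convergence of \eqref{IRGNM}, with exact and with inexact steps, from \eqref{tangcone} and a stability estimate for the signal. Section \ref{sec:tcc} defines $F$ and proves both conditions. Section \ref{sec:modex} applies the result to three sampling models, and Section \ref{sec:concl} discusses its limits.

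\section{Convergence}\label{sec:conv}

In this section $\cB=\C^n\times K$, where $K$ is a compact convex set in a finite dimensional space and $0\in K$. The operator $F$ is differentiable, maps into a finite dimensional normed space, and satisfies $F(0)=0$. We fix $\zdag=(\xdag,\varphi^\dagger)\in\cB$, put $y=F(\zdag)$, and let $\|y-\ydel\|\leq\delta$. Besides \eqref{tangcone} we assume that, for some norm $\|\cdot\|_w$ on $\C^n$,
\begin{equation}\label{stab}
\|x-\xdag\|_w\leq3\,\|F(z)-y\|\quad\mbox{for all }z=(x,\varphi)\in\cB\,.
\end{equation}
The following theorem is the argument of \cite[Theorem 1]{KP}, adapted to these hypotheses.

\begin{theorem}\label{th:conv}
Let \eqref{tangcone} and \eqref{stab} hold, and let $z_0=0$.
\begin{enumerate}
\item[(i)] Each problem \eqref{IRGNM} has a minimizer.
\item[(ii)] For any choice of the minimizers $z_k=(x_k,\varphi_k)$ and all $k\geq0$,
\[
\|x_k-\xdag\|_w\leq3\cdot2^{-k}\|\ydel\|+18\,\delta\,.
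\]
\item[(iii)] If $\delta>0$, the first index $k_*$ with $\|F(z_{k_*})-\ydel\|\leq7\delta$ satisfies
\[
k_*\leq1+\log_2(1+\|\ydel\|/\delta)\,,\qquad\|x_{k_*}-\xdag\|_w\leq24\,\delta\,.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The image of $\cB$ under an affine map is the sum of a subspace and a compact set. It is therefore closed and contains a point of minimal norm, which gives (i).

Put $e_k=\|F(z_k)-y\|$. Applying \eqref{tangcone} with $z=z_k$, once for $\tilde z=\zdag$ and once for $\tilde z=z_{k+1}$, we obtain
\begin{equation}\label{twosided}
Q_k(\zdag)\leq\delta+\tfrac15e_k\,,\qquad Q_k(z_{k+1})\geq e_{k+1}-\delta-\tfrac15(e_{k+1}+e_k)\,.
\end{equation}
Since $Q_k(z_{k+1})\leq Q_k(\zdag)$, it follows that $e_{k+1}\leq\frac12e_k+\frac52\delta$. Together with $e_0=\|y\|\leq\|\ydel\|+\delta$ this yields
\begin{equation}\label{ek}
e_k\leq2^{-k}(\|\ydel\|+\delta)+5\delta\,,
\end{equation}
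and (ii) follows from \eqref{stab}. By \eqref{ek}, the discrepancy is at most $7\delta$ once $2^k\geq1+\|\ydel\|/\delta$. Finally $e_{k_*}\leq8\delta$, so \eqref{stab} gives the error bound in (iii).
\end{proof}

For the complexity estimate we need bounded feasible sets and inexact minimization.

\begin{corollary}\label{cor:inexact}
Under the assumptions of Theorem \ref{th:conv}, let $\epsilon\in(0,1]$ and
\[
\cB'=\{(x,\varphi)\in\cB:\|x\|_w\leq6\|\ydel\|\}\,.
\]
Let $z_{k+1}\in\cB'$ be any point with $Q_k(z_{k+1})\leq\min_{\cB'}Q_k+\epsilon\|\ydel\|$. Then
\[
\|x_k-\xdag\|_w\leq18\,\delta+11\,\epsilon\|\ydel\|\quad\mbox{for all }k\geq\log_2(1/\epsilon)\,.
\]
\end{corollary}

\begin{proof}
Estimate \eqref{stab} at $z=0$ gives $\|\xdag\|_w\leq3(\|\ydel\|+\delta)$. If $\delta>\|\ydel\|$, every point of $\cB'$ therefore has error at most $12\delta$. Otherwise $\zdag\in\cB'$, and \eqref{twosided} gives $e_{k+1}\leq\frac12e_k+\frac52\delta+\frac54\epsilon\|\ydel\|$. Hence $e_k\leq6\delta+(2^{-k}+\frac52\epsilon)\|\ydel\|$, and we conclude by \eqref{stab}.
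\end{proof}

\section{The tangential cone condition for exponential sums}\label{sec:tcc}

A \emph{filter of width $L$} is a sequence $\varphi\in\C^\Z$ with $\varphi(u)=0$ for $|u|\geq L$. It acts by $(\varphi*x)(t)=\sum_u\varphi(u)x(t-u)$, and its symbol is $\sigma_\varphi(\theta)=\sum_u\varphi(u)e^{-iu\theta}$. The first lemma is a version of results in \cite{OHJN,Ostrovskii}. We include its short proof.

\begin{lemma}\label{lem:filter}
For $\xdag\in\cX_s$ and every integer $L\geq1$ there is a filter $\varphi$ of width $L$ with
\[
\varphi*\xdag=\xdag\,,\qquad0\leq\sigma_\varphi\leq1\,,\qquad L\|\varphi\|_2^2\leq s\,.
\]
\end{lemma}

\begin{proof}
Let $W\ni\xdag$ be shift invariant with $\dim W\leq s$. Let $\Pi$ be the orthogonal projector in $\C^L$ onto the space of restrictions of elements of $W$ to $[L]$. For $t\in\Z$ and $a\in[L]$, the vector $(\xdag(t-a+b))_{b\in[L]}$ is fixed by $\Pi$. Its $a$th entry is therefore $\xdag(t)=\sum_b\Pi_{ab}\xdag(t-a+b)$. Averaging over $a$ shows that
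\[
\varphi(u)=\frac1L\sum_{a-b=u}\Pi_{ab}
\]
reproduces $\xdag$. With the unit vector $v_\theta=L^{-1/2}(e^{ib\theta})_{b\in[L]}$ we have $\sigma_\varphi(\theta)=v_\theta^*\Pi v_\theta\in[0,1]$. Thus
\[
\|\varphi\|_2^2=\frac1{2\pi}\int_0^{2\pi}\sigma_\varphi^2\,d\theta\leq\frac1{2\pi}\int_0^{2\pi}\sigma_\varphi\,d\theta=\varphi(0)=\frac{\operatorname{tr}\Pi}{L}\leq\frac sL\,.\qedhere
\]
\end{proof}

A convolution needs values on both sides of a point, so we localize. A \emph{block} is an interval $J\subseteq[n]$ of $N=16L$ integers, where $L=L_J$ is a positive integer. For $i=1,\ldots,4$, let $J^i$ be obtained from $J^0=J$ by deleting $iL$ points at each end. We call $J^4$ the \emph{core} of $J$. It has $8L$ points.

We identify $J$ with $\Z/N\Z$ and write $\circledast$ for cyclic convolution. If $\varphi$ has width $L$, then $\varphi\circledast v$ agrees on $J^1$ with the ordinary convolution, and its values on $J^{i+1}$ depend only on those of $v$ on $J^i$. For $v\in\C^J$, let $\hat v$ be the unitary discrete Fourier transform, and put
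\[
\|v\|_J=\|v\|_2=\|\hat v\|_2\,,\qquad\|v\|_A=\|\hat v\|_1\,.
\]
Sequences defined on a larger set are tacitly restricted to $J$.

\begin{lemma}\label{lem:wiener}
Let $J$ be a block and $v\in\C^J$.
\begin{enumerate}
\item[(i)] For every filter $\varphi$ of width $L$ we have $\|\varphi\circledast v\|_A\leq4\sqrt L\,\|\varphi\|_2\|v\|_J$.
\item[(ii)] For $i\in\{1,3\}$ there is a function $\chi_{J,i}:J\to[0,1]$, independent of $v$, that equals $1$ on $J^{i+1}$, vanishes outside $J^i$, and satisfies $\|\chi_{J,i}v\|_A\leq4\|v\|_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Convolution with $\varphi$ multiplies $\hat v(l)$ by $\sigma_\varphi(2\pi l/N)$. Since $2L-1\leq N$, we have $\sum_l|\sigma_\varphi(2\pi l/N)|^2=16L\|\varphi\|_2^2$. The Cauchy-Schwarz inequality gives (i).

For (ii), let $P$ be $J^i$ without its last $L$ points, let $U=\{0,\ldots,L-1\}$, and put $\chi_{J,i}=L^{-1}1_P\circledast1_U$. This trapezoid has the stated values. It equals $\sum_la_le^{2\pi ilt/N}$ with $a_l=L^{-1}\widehat{1_P}(l)\widehat{1_U}(l)$, and $\sum_l|a_l|\leq L^{-1}\sqrt{|P|\,|U|}\leq4$. Multiplication by a character preserves $\|\cdot\|_A$, and the claim follows.
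\end{proof}

Now let a family $\cJ$ of blocks, a set $B\subseteq[n]$ and a weight $w:[n]\to(0,1]$ be given. We assume that $B$ and the cores form a partition of $[n]$, that $w$ has a constant value $w_J$ on the core of $J$, and that
\begin{equation}\label{overlap}
\sum_{J\in\cJ}w_J^2\,1_J(t)\leq6\,w(t)^2\quad\mbox{for all }t\in[n]\,.
\end{equation}
With $\|x\|_w=\|wx\|_2$, this implies $\sum_Jw_J^2\|x\|_J^2\leq6\|x\|_w^2$.

In each block we choose sample points $t_{J,1},\ldots,t_{J,q_J}\in J$, repetitions being allowed. The operator $S$ lists the values of $x$ on $B$ and at these points. The weights on such lists are defined by
\begin{equation}\label{Snorm}
\|Sx\|^2=\sum_{t\in B}w(t)^2|x(t)|^2+\sum_{J\in\cJ}w_J^2\|x\|_{\Omega_J}^2\,,\qquad\|x\|_{\Omega_J}^2=\frac{|J|}{q_J}\sum_{i=1}^{q_J}|x(t_{J,i})|^2\,.
\end{equation}
A block is twice as long as its core, so
\begin{equation}\label{Sbound}
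\|Sx\|\leq\sqrt{2n}\,\max_{t\in[n]}|x(t)|\,.
\end{equation}
Our only requirement on the sample points is that, for some $\kappa\geq5\cdot10^7s$,
\begin{equation}\label{samp}
\|v\|_J\leq2\|v\|_{\Omega_J}+\frac3{\sqrt\kappa}\|v\|_A\quad\mbox{for all }J\in\cJ,\ v\in\C^J\,.
\end{equation}

The unknown is $z=(x,(\varphi_J)_{J\in\cJ})$, where $x\in\C^n$ and $\varphi_J$ is a filter of width $L_J$. We define the admissible set, the forward operator and the data norm by
\begin{align}
\cB&=\{z:\ L_J\|\varphi_J\|_2^2\leq s\mbox{ for all }J\in\cJ\}\,,\nonumber\\
F(z)&=\Bigl(Sx,\ \bigl(\chi_{J,1}\,(x-\varphi_J\circledast x)\bigr)_{J\in\cJ}\Bigr)\,,\label{defF}\\
\|(a,b)\|&=\|a\|+\frac6{\sqrt\kappa}\Bigl(\sum_{J\in\cJ}w_J^2\|b_J\|_A^2\Bigr)^{1/2}\,.\nonumber
\end{align}
Given $\xdag\in\cX_s$, let $\zdag$ consist of $\xdag$ and the filters $\varphi_J^\dagger$ from Lemma \ref{lem:filter}. Then $\zdag\in\cB$. Since $\chi_{J,1}$ vanishes outside $J^1$, we have $y=F(\zdag)=(S\xdag,0)$. We identify $\ydel$ with $(\ydel,0)$. The step \eqref{IRGNM} then consists in minimizing
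\[
\|Sx-\ydel\|+\frac6{\sqrt\kappa}\Bigl(\sum_{J\in\cJ}w_J^2\,\bigl\|\chi_{J,1}\bigl(x-\varphi_{J,k}\circledast x-(\varphi_J-\varphi_{J,k})\circledast x_k\bigr)\bigr\|_A^2\Bigr)^{1/2}
\]
over $\cB$. This is a second order cone program.

\begin{theorem}\label{th:tcc}
Let \eqref{overlap} and \eqref{samp} hold. Then, for every $\xdag\in\cX_s$, the operator \eqref{defF} satisfies the stability estimate \eqref{stab} and the tangential cone condition \eqref{tangcone}.
\end{theorem}

\begin{proof}
We abbreviate $\eta=\sqrt{6s/\kappa}$, so that $\eta\leq1/2880$.

We first prove \eqref{stab}. Let $z\in\cB$ and $d=x-\xdag$. Fix a block $J$, and put
\[
r=x-\varphi_J\circledast x\,,\qquad b_J=\chi_{J,1}r\,,\qquad Gv=v-\varphi_J^\dagger\circledast v\,.
\]
By Lemma \ref{lem:filter}, $G$ is a Fourier multiplier with values in $[0,1]$. It therefore increases neither $\|\cdot\|_J$ nor $\|\cdot\|_A$. Since cyclic convolutions commute,
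\[
Gd=Gr+\varphi_J\circledast Gd+\varphi_J\circledast G\xdag-G\xdag\,.
\]
Here $G\xdag$ vanishes on $J^1$, so the last two terms vanish on $J^2$. Moreover $r=b_J$ on $J^2$, so $Gr=Gb_J$ on $J^3$. As $d=\varphi_J^\dagger\circledast d+Gd$, we arrive at
\begin{equation}\label{identity}
d=\varphi_J^\dagger\circledast d+\varphi_J\circledast Gd+Gb_J\quad\mbox{on }J^3\,.
\end{equation}
By Lemma \ref{lem:wiener}(i) and the constraint in $\cB$, each of the first two terms on the right has $A$-norm at most $4\sqrt s\,\|d\|_J$. The third has $A$-norm at most $\|b_J\|_A$. We multiply \eqref{identity} by $\chi_{J,3}$, which vanishes outside $J^3$, and use Lemma \ref{lem:wiener}(ii) to get
\[
\|\chi_{J,3}d\|_A\leq32\sqrt s\,\|d\|_J+4\|b_J\|_A\,.
\]
Now apply \eqref{samp} to $v=\chi_{J,3}d$. Since $v=d$ on the core and $|v|\leq|d|$ everywhere,
\[
\Bigl(\sum_{t\in J^4}|d(t)|^2\Bigr)^{1/2}\leq2\|d\|_{\Omega_J}+96\sqrt{\frac s\kappa}\,\|d\|_J+\frac{12}{\sqrt\kappa}\|b_J\|_A\,.
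\]
We multiply by $w_J$ and take the Euclidean norm over all blocks. The set $B$ is included as one more component, for which the contribution to $\|d\|_w$ equals the contribution to $\|Sd\|$. Minkowski's inequality and \eqref{overlap} give
\[
\|d\|_w\leq2\|Sd\|+96\,\eta\|d\|_w+\frac{12}{\sqrt\kappa}\Bigl(\sum_Jw_J^2\|b_J\|_A^2\Bigr)^{1/2}=2\|F(z)-y\|+96\,\eta\|d\|_w\,.
\]
Since $96\,\eta\leq1/30$, this proves \eqref{stab}.

We turn to \eqref{tangcone}. The only nonlinear term in $F$ is bilinear, so for $z,\tilde z\in\cB$
\[
F(\tilde z)-F(z)-F'(z)(\tilde z-z)=\Bigl(0,\ \bigl(-\chi_{J,1}\,((\tilde\varphi_J-\varphi_J)\circledast(\tilde x-x))\bigr)_{J\in\cJ}\Bigr)\,.
\]
The constraint gives $\sqrt{L_J}\,\|\tilde\varphi_J-\varphi_J\|_2\leq2\sqrt s$. By Lemma \ref{lem:wiener}, the component with index $J$ thus has $A$-norm at most $32\sqrt s\,\|\tilde x-x\|_J$. Using \eqref{overlap} again, we obtain
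\[
\|F(\tilde z)-F(z)-F'(z)(\tilde z-z)\|\leq192\,\eta\|\tilde x-x\|_w\leq\tfrac1{15}\bigl(\|\tilde x-\xdag\|_w+\|x-\xdag\|_w\bigr)\,.
\]
Inserting \eqref{stab} for $\tilde z$ and for $z$ yields \eqref{tangcone}.
\end{proof}

\begin{corollary}\label{cor:alg}
Let \eqref{overlap} and \eqref{samp} hold, and let $\varepsilon\in(0,1]$. For all $\xdag\in\cX_s$ and all data satisfying \eqref{delta}, $O(\log(2n/\varepsilon))$ inexact steps of \eqref{IRGNM} produce $\hat x\in\C^n$ with
\[
\|\hat x-\xdag\|_w\leq19\,\delta+\varepsilon\|\xdag\|_2\,.
\]
The computing time is polynomial in $n$, the length of $\ydel$, $\log(1/\varepsilon)$ and $\log(1/\min w)$.
\end{corollary}

\begin{proof}
By Theorem \ref{th:tcc}, we may apply Corollary \ref{cor:inexact} with $\epsilon=\varepsilon/(11\sqrt{2n})$. The error bound follows, because $\|\ydel\|\leq\delta+\sqrt{2n}\,\|\xdag\|_2$ by \eqref{Sbound}.

If $\ydel=0$, then $\hat x=0$. Otherwise we may rescale to $\|\ydel\|=1$. The set $\cB'$ is then a product of ellipsoids centered at $0$, of total dimension $O(n)$. Their semiaxes, the reciprocals of the semiaxes, and the Lipschitz constant of the convex function $Q_k$ are bounded by a polynomial in $n$ and $1/\min w$, uniformly in $k$. The ellipsoid method \cite{GLS} therefore finds an $\epsilon/2$-minimizer in the stated time. Shrinking it slightly towards $0$ and rounding gives an $\epsilon$-minimizer in $\cB'$ whose bit length is bounded independently of $k$.
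\end{proof}

\section{Model examples}\label{sec:modex}

It remains to choose blocks and sample points. We use the theorem of Haviv and Regev \cite{HR} in the following special case. There are absolute constants $C$ and $\kappa_0$ with the following property. For all integers $\kappa_0\leq\kappa\leq N$ there is
\[
q=q(N,\kappa)\leq C\kappa\log^2\kappa\,\log N
\]
such that $q$ independent uniform points $t_i\in\Z/N\Z$ satisfy, with probability at least $1-N^{-2}$,
\begin{equation}\label{rip}
\frac12\|v\|_2^2\leq\frac Nq\sum_{i=1}^q|v(t_i)|^2\leq\frac32\|v\|_2^2\quad\mbox{whenever $\hat v$ has at most $\kappa$ nonzero entries.}
\end{equation}
The failure probability given in \cite{HR} is $2^{-\Omega(\log N\log\kappa)}$, which is at most $N^{-2}$ for large $\kappa_0$. Property \eqref{rip} implies the inequality in \eqref{samp}, see the appendix. From now on $\kappa=s\max\{\kappa_0,5\cdot10^7\}$.

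\medskip

Our first example concerns the whole window. Let $n\geq2$ be a power of two, let $w\equiv1$, and let $L_0$ be the smallest power of two with $L_0\geq\kappa$. If $n<32L_0$, take $B=[n]$ and no blocks. Otherwise let $\cJ$ consist of the integer intervals
\[
(4L,20L]\,,\qquad L=L_0,\,2L_0,\,4L_0,\ldots,n/32\,,
\]
and their images under $t\mapsto n+1-t$. Let $B$ consist of the first and the last $8L_0$ points of $[n]$. In each block, draw $q(|J|,\kappa)$ independent uniform points.

\begin{theorem}\label{th:main}
This design uses $m=O(s\log^2(2s)\log^2n)$ samples, with an absolute implied constant.
\begin{enumerate}
\item[(i)] With probability at least $0.99$, the following holds simultaneously for all $\xdag\in\cX_s$, all data satisfying \eqref{delta}, and all $\varepsilon\in(0,1]$. The method of Corollary \ref{cor:alg} computes $\hat x$ satisfying \eqref{goal} in time polynomial in $n$ and $\log(1/\varepsilon)$.
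\item[(ii)] If $\ydel=S(\xdag+g)$, one can take $\delta=\sqrt{2n}\max_t|g(t)|$ in (i). If $g\in\C^n$ is fixed before the points are drawn, then with probability at least $0.9$
\[
\|\hat x-\xdag\|_2\leq171\,\|g\|_2+\varepsilon\|\xdag\|_2\,.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The cores $(8L,16L]$, their mirror images and $B$ partition $[n]$, and all blocks lie in $[n]$. A point $t$ belongs to $(4L,20L]$ only if $t/20\leq L<t/4$, which leaves at most three powers of two. Counting the mirror images as well gives \eqref{overlap}. There are at most $2\log_2n$ blocks and $|B|\leq64\kappa$, which gives the bound on $m$.

The probability that \eqref{rip} fails in some block is at most $\sum_J|J|^{-2}\leq\frac83(16\kappa)^{-2}<0.01$. Thus (i) follows from Corollary \ref{cor:alg}.

The first claim in (ii) is \eqref{Sbound}. For the second, \eqref{Snorm} and \eqref{overlap} give
\begin{equation}\label{mean}
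\mathbb{E}\|Sg\|^2=\sum_{t\in B}|g(t)|^2+\sum_J\|g\|_J^2\leq7\|g\|_2^2\,.
\end{equation}
By Markov's inequality, $\|Sg\|\leq9\|g\|_2$ except with probability $7/81<0.09$.
\end{proof}

\begin{remark}\label{rem:opt}
An interval of arbitrary length is the union of two intervals whose length is a power of two, so the restriction on $n$ costs only a constant factor.

The sample size is optimal up to the logarithms. If $m<2s\leq n$, some nontrivial combination of $2s$ distinct exponentials vanishes at all sample points, and it does not vanish on $[n]$. Splitting it in two gives different elements of $\cX_s$ with equal data.

Some concentration of samples at the ends is also necessary. The signals $\lambda^{t-1}$ with $\lambda\to0$ show that no stable method on the whole window can omit the point $t=1$.
\end{remark}

Our second example is uniform sampling, as in \cite{TBSR,ChenChi}. By Remark \ref{rem:opt} we must give up the ends of the window, and we recover its central half.

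\begin{corollary}\label{cor:unif}
Let $n=32\ell L$ with integers $\ell\geq1$ and $L\geq\max\{\kappa,\ell\}$, and fix $\xdag\in\cX_s$ and $g\in\C^n$. Observe $\xdag+g$ at $m\geq C\ell s\log^2(2s)\log n$ independent uniform points of $[n]$, where $C$ is a sufficiently large absolute constant. Then one can compute in polynomial time an $\hat x$ such that, with probability at least $0.9$,
\[
\Bigl(\sum_{n/4<t\leq3n/4}|\hat x(t)-\xdag(t)|^2\Bigr)^{1/2}\leq171\,\|g\|_2+20\cdot2^{-\ell}\|\xdag\|_2\,.
\]
\end{corollary}

\begin{proof}
Divide $[n]$ into $4\ell$ consecutive cells of length $8L$, and put $w=2^{-\max\{0,\,\ell+1-i,\,i-3\ell\}}$ on the $i$th cell. Let $B$ be the union of the first and the last cell, and let every other cell be the core of a block. Then $w=1$ on the central half and $w=2^{-\ell}$ on $B$. A point can only lie in the block of its own cell and in that of one neighboring cell. Hence \eqref{overlap} holds, even with $5$ in place of $6$.

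Regard the sample as the beginning of an infinite independent sequence. Assign to each block $J$ the first $q=q(16L,\kappa)$ points that fall into it. These are independent and uniform in $J$, so \eqref{rip} holds in all blocks except with probability $4\ell(16L)^{-2}<0.01$.

Among the first $m$ points, the number in $J$ is binomial with mean $m/(2\ell)$. For large $C$ this mean is at least $\max\{2q,8\log(400\ell)\}$. By Chernoff's bound, all assigned points are among the first $m$, except with probability $0.01$.

As data we use the observed values at the assigned points and the value $0$ for the components belonging to $B$. Then \eqref{delta} holds with $\delta=\delta_0+2^{-\ell}\|\xdag\|_2$, where $\delta_0^2=\sum_Jw_J^2\|g\|_{\Omega_J}^2$. Since $\mathbb{E}\,\delta_0^2\leq5\|g\|_2^2$, we have $\delta_0\leq9\|g\|_2$ except with probability $5/81$. Corollary \ref{cor:alg} with $\varepsilon=2^{-\ell}$ completes the proof.
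\end{proof}

Our last example is the continuous time problem of \cite{CKPS,ChenPrice,SSWZ}, with the time interval scaled to $[0,1]$. We need the inequality
\begin{equation}\label{markov}
\|f'\|_{L^2(0,1)}\leq(\Lambda+C_1s^2)\|f\|_{L^2(0,1)}\quad\mbox{for }f(\tau)=\sum_{j=1}^sc_je^{i\omega_j\tau},\quad\omega_j\in[-\Lambda,\Lambda]\,,
\end{equation}
where $C_1\geq1$ is an absolute constant. It is derived in the appendix.

\begin{corollary}\label{cor:cont}
Let $f$ be as in \eqref{markov}, let $g$ be a fixed square integrable function on $[0,1]$, and let $\varepsilon\in(0,\frac12]$. From the values of $f+g$ at
\[
O\Bigl(s\log^2(2s)\,\log^2\frac{\Lambda+s}{\varepsilon}\Bigr)
\]
nonadaptively chosen random points, one can compute in time polynomial in $s$, $\Lambda$ and $1/\varepsilon$ a function $\tilde f$ such that, with probability at least $0.9$,
\[
\|\tilde f-f\|_{L^2(0,1)}\leq171\,\|g\|_{L^2(0,1)}+3\varepsilon\|f\|_{L^2(0,1)}\,.
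\]
\end{corollary}

\begin{proof}
Let $n$ be the smallest power of two with $n\geq(\Lambda+C_1s^2)/\varepsilon$. Draw $u$ uniformly from $[0,1)$, and put $\tau_t=(t-1+u)/n$. The sequence $\xdag(t)=f(\tau_t)$ belongs to $\cX_s$. We apply Theorem \ref{th:main}, with sample points independent of $u$, to the data $(f+g)(\tau_t)$.

Averaging \eqref{mean} over $u$ shows that the data error $\delta$ satisfies $\mathbb{E}\,\delta^2\leq7n\|g\|_{L^2}^2$. Hence, with probability at least $0.9$, both \eqref{goal} and $\delta\leq9\sqrt n\,\|g\|_{L^2}$ hold.

For $x\in\C^n$, let $Ex$ be the step function with value $x(t)$ on $I_t=[(t-1)/n,t/n)$. Then $\|Ex\|_{L^2}=n^{-1/2}\|x\|_2$. On $I_t$ we have $|f-f(\tau_t)|^2\leq n^{-1}\int_{I_t}|f'|^2$, so \eqref{markov} gives
\[
\|E\xdag-f\|_{L^2}\leq n^{-1}\|f'\|_{L^2}\leq\varepsilon\|f\|_{L^2}\,.
\]
In particular $n^{-1/2}\|\xdag\|_2\leq2\|f\|_{L^2}$. The claim follows from \eqref{goal} for $\tilde f=E\hat x$.
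\end{proof}

\section{Conclusions and remarks}\label{sec:concl}

We have shown that stable recovery of exponential sums requires no separation of frequencies, no randomness of coefficients, and only nearly linearly many samples. Convergence of the Ivanov type IRGNM is global here, because the bound on the filters alone makes the linearization error small in the chosen data norm. The filters themselves need not converge. As a by-product, \eqref{stab} at $z=0$ shows that the design of Theorem \ref{th:main} satisfies $\|x\|_2\leq3\|Sx\|$ for all $x\in\cX_s$ simultaneously.

The improvement over \cite{CKPS,SSWZ} concerns the number of samples and, in discrete time, the uniformity of the guarantee. Those algorithms run in time polylogarithmic in the bandwidth, whereas ours is polynomial in it. Our output is also not itself a sum of $s$ exponentials. If a sparse representation is wanted, one can run the algorithm of \cite{CKPS} on $\tilde f$, at no further cost in samples. The constant in $\kappa$ is far too large for practical use, and we have neither optimized it nor tested the method numerically. The optimal power of the logarithms, and nearly linear sample size together with sublinear running time, are not settled here.

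\section*{Appendix}

To derive \eqref{samp} from \eqref{rip} we use a standard decomposition, cf.\ \cite[Chapter 6]{FR}. Order the Fourier coefficients of $v$ by decreasing modulus and split them into consecutive groups of $\kappa$, the last one possibly shorter. This gives $v=v_0+v_1+\ldots$ with $\|v_i\|_J\leq\kappa^{-1/2}\|v_{i-1}\|_A$ for $i\geq1$. Hence
\[
\beta:=\sum_{i\geq1}\|v_i\|_J\leq\kappa^{-1/2}\|v\|_A\,.
\]
By \eqref{rip},
\[
\|v_0\|_J\leq\sqrt2\,\|v_0\|_{\Omega_J}\leq\sqrt2\,\|v\|_{\Omega_J}+\sqrt3\,\beta\,.
\]
Thus $\|v\|_J\leq\sqrt2\,\|v\|_{\Omega_J}+(1+\sqrt3)\beta$, which implies \eqref{samp}.

Inequalities of the type \eqref{markov} are studied in \cite{Erdelyi}. We deduce the version needed here from the following result of K\'os \cite{Kos}, see also \cite{Erdelyi}. There is an absolute constant $C_2$ such that $|f(0)|\leq C_2s\|f\|_{L^2(0,1)}$ for every sum $f$ of $s$ exponentials with real frequencies. By reflection, the same bound holds for $|f(1)|$.

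Let $D$ be differentiation on the span of the functions $e^{i\omega_j\tau}$, equipped with the inner product of $L^2(0,1)$. Since
\[
\langle(D+D^*)f,f\rangle=|f(1)|^2-|f(0)|^2\,,
\]
the operator $D+D^*$ is a difference of two rank one operators of norm at most $C_2^2s^2$. Its Frobenius norm is therefore at most $2C_2^2s^2$. In a Schur basis, $D=\operatorname{diag}(i\omega_j)+R$ with $R$ strictly upper triangular, and $D+D^*=R+R^*$. Consequently
\[
\|R\|\leq\|R\|_F=\frac1{\sqrt2}\|D+D^*\|_F\leq\sqrt2\,C_2^2s^2\,,
\]
which proves \eqref{markov}.

\end{document}
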